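\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\spt}{\mathrm{spt}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{The longest edge of the optimal random matching for power costs on bounded convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two independent samples of $n$ uniform points in a bounded convex domain of $\R^d$, $d\geq3$, are matched so as to minimize the sum of the $p$-th powers of the distances. For every $p>1$ we prove that an edge is longer than $t\,n^{-1/d}$ with probability at most $Ce^{-t^d/C}$, uniformly in $n$, and that the exponent $d$ is sharp. As a consequence the longest edge has order exactly $(\log n/n)^{1/d}$, which is the smallest order that any matching can achieve. This goes beyond the recent moment bounds of Goldman, Koch and Trevisan, which hold on the torus and up to logarithmic factors.
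\end{abstract}

\section{Introduction}

The subject of this paper is the random matching problem
\begin{equation}\label{matching}
\min\left\{\sum_{i=1}^n|X_i-Y_{\sigma(i)}|^p\;:\;\sigma\mbox{ a permutation of }\{1,\dots,n\}\right\},
\end{equation}
where the points $X_i,Y_i$ are independent and uniform in a bounded convex domain of $\R^d$. We always take $d\geq 3$ and $p>1$.

The size of the minimal value is well understood: a typical edge has length of order $n^{-1/d}$ (see \cite{GT}, and \cite{AKT} for the logarithmic correction in the plane). One also knows how short \emph{all} the edges can be made. The best possible longest edge has order $(\log n/n)^{1/d}$ (see \cite{SY,GS}), and two Poisson processes can be matched with edge lengths having tails $e^{-t^d/C}$ (see \cite{HPPS}). These matchings are built for the purpose. The minimizer of \eqref{matching} only sees an average, and could well accept a few much longer edges. We show that it does not.

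This is a question of Lipschitz regularity for the Kantorovich potentials. For $p=2$ and away from the boundary, the theory of \cite{GHO} compares the displacement with the gradient of the solution of a linear Poisson equation, with errors that can be summed over the scales (see also \cite{AGT} in the plane). It uses a special feature of the quadratic cost: translating one of the two samples does not change the optimal permutation. Much less is known for other exponents. D'Achille, Mattesini and Trevisan \cite{DMT} bound the longest edge in the cube by $n^{-p/(d(p+d))+o(1)}$, and conjecture that all the moments of the edge length have their natural order. Goldman, Koch and Trevisan \cite{GKT} prove this on the torus up to logarithmic factors, through an approximation by an equation of $p$-Laplace type (see also \cite{Koch}). Our tail estimate contains the case $p>1$ of the conjecture, but it is an estimate of a different kind. The comparison with a $p$-Laplace equation leaves at each scale an error which does not decay with the scale. Such errors are compatible with $L^q$ bounds, but in $L^\infty$ they accumulate over about $\log n$ scales.

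Our starting point is the note of Ferrari and Santambrogio \cite{FS} on the JKO scheme, which extends an argument of Lee \cite{Lee} to convex domains. They look at the point where the displacement is maximal, exclude the boundary, and use the Monge--Amp\`ere equation at that point. The outcome is a Lipschitz estimate for one implicit step which loses so little that it can be iterated. We use this idea twice, in the two-point form of the maximum principle (see \cite{IL,AC}), and we iterate over length scales instead of time steps. Going from large to small scales by comparison with an effective equation is the strategy of \cite{AL,AS} in homogenization. Here, however, no $C^{1,\beta}$ estimate is known for the effective equation, and the maximum principle replaces it. The proof has three ingredients:
\begin{itemize}
\item a maximum principle showing that an optimal transport of the Lebesgue measure of a convex set onto itself, with sublinear potentials, is trivial;
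\item an effective convex energy, obtained with an algebraic error from concentration and Jensen's inequality, whose strict convexity comes from translating one sample;
\item an implicit Euler step for this energy, which improves a Lipschitz approximation of the potential while adding only a summable amount to its Lipschitz constant.
\end{itemize}
The cases $p=1$ and $d=2$ are not covered.

\section{Main result}

Let $d\geq3$, $p>1$, and let $\Omega_0\subset\R^d$ be a compact convex set of volume one. We set $c(z)=|z|^p/p$ and call $c^*$ its Legendre transform. Balls $B_r(x)$ are closed, and $B_r=B_r(0)$. Unless otherwise stated, $C$ is a constant which depends only on $p$ and $\Omega_0$ and may change from line to line.

We need the following facts on duality (see Chapter 1 of \cite{OTAM}). Let $\pi$ be an optimal plan for the cost $c(y-x)$ between two measures of equal mass on a convex body $\Omega$. Then there are Lipschitz functions $u,v$ on $\Omega$ such that
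\begin{gather}
v(y)\leq u(x)+c(y-x)\quad\mbox{on }\Omega\times\Omega,\label{dual}\\
\mbox{the equality set $\Gamma$ of \eqref{dual} carries $\pi$, and both its projections are $\Omega$.}\label{contact}
\end{gather}
We say that $x$ and $y$ are \emph{partners} if $(x,y)\in\Gamma$. In this case $\nabla u(x)$ and $\nabla v(y)$ equal $\nabla c(y-x)$ whenever they exist. We put
$$D(x)=\max\{|y-x|\,:\,(x,y)\in\Gamma\},$$
so that $|\nabla u|\leq D^{p-1}$ a.e. and every edge starting from $x$ has length at most $D(x)$.

Our result is the following.

\begin{theorem}\label{main}
Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent and uniform in $\Omega_0$, and let $\sigma$ be optimal in \eqref{matching} (ties, if any, are broken at random). Then, for all $n\geq1$ and $t\geq0$,
\begin{equation}\label{tail}
\PP\left(|X_1-Y_{\sigma(1)}|\geq t\,n^{-1/d}\right)\leq Ce^{-t^d/C},
\end{equation}
and the same probability is at least $e^{-Ct^d}$ when $t^d\leq n/C$. Moreover, with probability tending to one as $n\to\infty$,
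\begin{equation}\label{longest}
\frac1C\left(\frac{\log n}{n}\right)^{1/d}\leq\max_{i}|X_i-Y_{\sigma(i)}|\leq C\left(\frac{\log n}{n}\right)^{1/d}.
\end{equation}
\end{theorem}

\section{The proof}

We begin with the two maximum principles, which are deterministic. We then zoom around an edge which is almost the longest one, and show that the potential grows sublinearly around it unless a very unlikely event occurs.

\subsection{The computation}

\subsubsection{If both marginals are uniform}

\begin{lemma}\label{liouville}
Let $\Omega\subset\R^d$ be closed and convex with non-empty interior, possibly unbounded. Let $u,v$ be continuous on $\Omega$ and satisfy \eqref{dual} and \eqref{contact}, where both marginals of $\pi$ are the Lebesgue measure on $\Omega$. Suppose that $|u(x)|+|v(x)|\leq C_0(1+|x|)^{1-\alpha}$ for some $C_0$ and $\alpha\in(0,1)$. Then $u$ and $v$ are equal to the same constant, and hence $\Gamma$ is the diagonal.
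\end{lemma}

\begin{proof}
We may assume that $0$ is interior to $\Omega$. Note that $\Gamma$ is closed and, by the growth assumption, the partners of the points of a bounded set form a bounded set. Fix $K>0$, define $\omega$ by $\omega(0)=0$ and $\omega'(r)=K+K(1+r)^{-\alpha/2}$, and set, for large $R$,
$$\Phi(x,y)=\omega(|x-y|)+R^{-1-\alpha}(|x|^2+|y|^2).$$
In this proof constants may depend on $K,C_0,\alpha$, but not on $R$. The function $u(x)-v(y)-\Phi(x,y)$ has a maximum point $(x_0,y_0)$ in $\Omega\times\Omega$. Comparison with $(0,0)$ gives $|x_0|+|y_0|\leq CR$. Choose $(x_0,y_1)$ and $(x_1,y_0)$ in $\Gamma$. By \eqref{dual}, the functions
\begin{equation}\label{two}
x\mapsto -c(y_1-x)-\Phi(x,y_0),\qquad y\mapsto -c(y-x_1)-\Phi(x_0,y)
\end{equation}
are maximal on $\Omega$ at $x_0$ and $y_0$ respectively. Moving $x_0$ towards $y_1$ and $y_0$ towards $x_1$ we get, for large $R$,
$$|y_1-x_0|,\ |y_0-x_1|\leq b:=(3K)^{1/(p-1)}.$$
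We claim that $r:=|x_0-y_0|\leq b$ for large $R$. Suppose instead $r>b$, and set $e=(x_0-y_0)/r$.

\emph{The maximum is not on the boundary.} The gradient at $x_0$ of the first function in \eqref{two} is
$$V=\nabla c(y_1-x_0)+\frac{\omega'(r)}{r}(y_0-x_0)+2R^{-1-\alpha}(0-x_0).$$
It is a non-negative combination of the vectors from $x_0$ to $y_1$, $y_0$ and $0$, and the last coefficient is positive. Hence $x_0+aV$ is interior to $\Omega$ for small $a>0$. Maximality forces $V=0$, so $x_0$ itself is interior. The same holds for $y_0$, and
$$\xi_1:=\nabla c(y_1-x_0)=\omega'(r)e+O(R^{-\alpha}),\qquad \xi_2:=\nabla c(y_0-x_1)=\omega'(r)e+O(R^{-\alpha}).$$

\emph{The Monge--Amp\`ere equation.} The identity $V=0$ shows that $y_1$ is the only partner of $x_0$, and that $y_1\neq x_0$. The partners of points near $x_0$ are thus near $y_1$. So, near $x_0$, the function $u$ is a supremum of uniformly $C^2$ functions $v(y)-c(y-\cdot)$, and it is semi-convex. In the same way $v$ is semi-concave near $y_0$.

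By Alexandrov's theorem (Theorem 14.25 in \cite{villani}), for a.e. $x$ near $x_0$ the subgradients of $u$ at $x+z$ have the form $\nabla u(x)+D^2u(x)z+o(|z|)$. Let $y$ be the partner of such a point and $A=D^2c^*(\nabla u(x))$. The partners of $x+z$ then have the form $y+(I+AD^2u(x))z+o(|z|)$. Because of the marginals of $\pi$, the partners of a small ball around $x$ fill a set at least as large as this ball. Therefore
$$|\det(I+AD^2u(x))|\geq1.$$
Moreover $D^2u(x)\geq-D^2c(y-x)=-A^{-1}$, so the eigenvalues of $I+AD^2u(x)$ are non-negative. The arithmetic-geometric inequality, and the same argument for $v$, give
\begin{equation}\label{traces}
\Tr\big(D^2c^*(\nabla u)D^2u\big)\geq0\ \mbox{ a.e. near }x_0,\qquad \Tr\big(D^2c^*(\nabla v)D^2v\big)\leq0\ \mbox{ a.e. near }y_0.
\end{equation}

\emph{The second order condition.} Make the maximum strict by subtracting $|x-x_0|^4+|y-y_0|^4$. By Jensen's lemma (Lemma A.3 in \cite{CIL}), the local maxima of small linear perturbations fill a set of positive measure in every neighborhood of $(x_0,y_0)$. We thus find points $(x,y)\to(x_0,y_0)$ where \eqref{traces} holds, $\nabla u(x)\to\xi_1$, $\nabla v(y)\to\xi_2$, and
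$$\begin{pmatrix}D^2u(x)&0\\0&-D^2v(y)\end{pmatrix}\leq D^2\Phi(x_0,y_0)+o(1).$$
Let $S_1,S_2$ be the square roots of $D^2c^*(\nabla u(x))$ and $D^2c^*(\nabla v(y))$, and let $e,e_2,\dots,e_d$ be an orthonormal basis. We test the inequality on $(S_1e,-S_2e)$ and on $(S_1e_i,S_2e_i)$ for $i\geq2$, and we sum. The left-hand side is non-negative by \eqref{traces}. In the limit, $S_1$ and $S_2$ are within $CR^{-\alpha}$ of $D^2c^*(\omega'(r)e)^{1/2}$, which has $e$ as an eigenvector with eigenvalue at least $1/C$. The Hessian of $\omega(|\cdot|)$ at $re$ is $\omega''e\otimes e+\frac{\omega'}{r}(I-e\otimes e)$, and $\omega''<0$. We obtain
$$0\leq-\frac1C(1+r)^{-1-\alpha/2}+C\frac{R^{-2\alpha}}{r}+CR^{-1-\alpha}.$$
After multiplying by $1+r$ and using $b<r\leq CR$, this reads $R^{-\alpha/2}\leq CR^{-\alpha}$, which is false for large $R$. The claim is proved.

Now $u(x_0)-v(y_0)\leq v(y_1)-u(x_1)\leq c(y_1-x_1)\leq(3b)^p$. Hence $u(x)-v(y)\leq\Phi(x,y)+(3b)^p$ for all $x,y$. Letting $R\to\infty$ and then $K\to0$ gives $u(x)\leq v(y)$ for all $x,y$. Since $v\leq u$ by \eqref{dual}, the lemma follows.
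\end{proof}

\subsubsection{One implicit step}

Let $W$ be a smooth, bounded, strictly convex open set. Let $\tilde H(\xi)=G(|\xi|)$ be a smooth function on $\R^d$ whose Hessian lies between two positive multiples of the identity. For $f$ Lipschitz and $\tau>0$, let $w$ be the minimizer of
\begin{equation}\label{step}
\int_W\frac{|w-f|^2}{2\tau}+\tilde H(\nabla w).
\end{equation}
It is bounded by truncation, it belongs to $C^1(\overline W)$ by the regularity theory for conormal problems \cite{Lieberman}, and it belongs to $C^2(W)$ by interior Schauder estimates. It solves
$$w-\tau\,\nabla\cdot(\nabla\tilde H(\nabla w))=f\ \mbox{ in }W,\qquad \nabla w\cdot\mathbf n=0\ \mbox{ on }\partial W.$$
This regularity is only used qualitatively.

\begin{lemma}\label{implicit}
Let $K\geq0$ and $\delta,\lambda>0$. Suppose that $|f(x)-f(y)|\leq K|x-y|+\delta$ on $W$ and that
$$4\tau\lambda\big(G'(K+3\lambda)-G'(K+\lambda)\big)\geq\delta^2.$$
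Then $\Lip(w)\leq K+3\lambda$.
\end{lemma}

\begin{proof}
Define $\omega$ by $\omega(0)=0$ and $G'(\omega'(r))=G'(K+3\lambda)-\frac{\delta r}{4\tau}$, up to the value $r_0$ where $\omega'$ reaches $K+\lambda$. After $r_0$ set $\omega'=K+\lambda$. The assumption says that $\lambda r_0\geq\delta$.

Suppose that $w(x)-w(y)-\omega(|x-y|)$ has a positive maximum on $\overline W\times\overline W$, at a point with $x-y=re$, $r>0$, $|e|=1$. If $x\in\partial W$, the derivative in $x$ along $-\mathbf n(x)$ is $\omega'(r)\,e\cdot\mathbf n(x)>0$, which is impossible. The same applies to $y$. Both points are thus interior and $\nabla w(x)=\nabla w(y)=\omega'(r)e$.

Translating $x$ and $y$ together gives $D^2w(x)\leq D^2w(y)$. If $r<r_0$, moving them in opposite directions gives also $w_{ee}(x)-w_{ee}(y)\leq4\omega''(r)$. The matrix $A=D^2\tilde H(\omega'(r)e)$ is positive and $Ae=G''(\omega'(r))e$. Therefore $\tau\,\Tr\big(A(D^2w(x)-D^2w(y))\big)$ is always non-positive, and it is at most $4\tau G''(\omega')\omega''=-\delta$ if $r<r_0$. The equation then gives
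$$w(x)-w(y)\leq Kr\ \mbox{ if }r<r_0,\qquad w(x)-w(y)\leq Kr+\delta\ \mbox{ if }r\geq r_0.$$
In both cases $w(x)-w(y)\leq(K+\lambda)r\leq\omega(r)$, a contradiction. We conclude using $\omega(r)\leq(K+3\lambda)r$.
\end{proof}

\subsection{Treating the randomness}

\subsubsection{Reduction to an almost longest edge}

It is convenient to change the origin and the unit of length. Let $\Omega$ be a translated and dilated copy of $\Omega_0$ which contains $0$, and let the points $X_i,Y_i$ be uniform in $\Omega$. We set
$$L=\mathrm{diam}\,\Omega,\qquad N=\frac n{|\Omega|},\qquad\mu=\frac1N\sum_i\delta_{X_i},\qquad\nu=\frac1N\sum_i\delta_{Y_i},$$
so that $\EE\mu=\EE\nu$ is the Lebesgue measure on $\Omega$. The objects $\pi,u,v,D$ now refer to $\mu$ and $\nu$.

\begin{proposition}\label{peak}
There is $\kappa\in(0,1/2)$, depending only on $p$ and $d$, with the following property. If $L,N\geq1$ then, outside an event of probability at most $Ce^{-N/C}$, no choice of $\pi,u,v$ satisfies both $\sup_{\Omega\cap B_1}D\geq1$ and
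\begin{equation}\label{growth}
D(x)\leq8(1+|x|)^\kappa\quad\mbox{for all }x\in\Omega.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{peak}]
Dilate so that $N=1$. Fix $x_0\in\Omega$ and $1\leq t\leq L$, and suppose $D(x)\geq t$ for some $x\in B_t(x_0)$. We select a better point by a standard doubling argument (as in \cite{PQS}). If some $x'$ satisfies
$$D(x')>2D(x)\left(1+\frac{|x'-x|}{D(x)}\right)^\kappa,$$
we replace $x$ with $x'$ and start again. At each move $D$ at least doubles and $|x'-x|\leq D(x')^{1/\kappa}$. The process therefore stops, at a point $x_*$ with $|x_*-x_0|\leq3D(x_*)^{1/\kappa}$.

Take $b=2^kt$, $k\geq0$, with $b\leq D(x_*)<2b$. Then $x_*$ is within distance $b$ of a point $z$ of a deterministic net of $\Omega\cap B_{3(2b)^{1/\kappa}}(x_0)$ which has at most $Cb^{d/\kappa}$ elements. Since the process has stopped, $D\leq8b(1+|\cdot-z|/b)^\kappa$ on $\Omega$. With $z$ as origin and $b$ as unit of length we have $N=b^d$, and both conditions of the proposition hold. Hence, outside an event of probability at most
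$$\sum_{k\geq0}C(2^kt)^{d/\kappa}e^{-(2^kt)^d/C}\leq Ce^{-t^d/C},$$
we have $D<t$ on $\Omega\cap B_t(x_0)$.

Cover $\Omega$ with $Cn/t^d$ such balls. The number of points $X_i$ in each of them has second moment at most $Ct^{2d}$. By the Cauchy--Schwarz inequality, the expected number of edges of length at least $t$ is at most $Cne^{-t^d/C}$. This is \eqref{tail}, the cases $t<1$ and $t>L$ being trivial. The upper bound in \eqref{longest} follows by a union bound.

The lower bounds hold for any matching. A ball of radius $t$ around $X_1$ contains no $Y_j$ with probability at least $(1-|B_1|t^d/n)^n\geq e^{-Ct^d}$, if $t^d\leq n/C$. Next, for large $n$, take at least $n^{3/4}$ disjoint balls of volume $\frac14\log n$ in $\Omega$. Each is free of points $Y_j$ with probability at least $n^{-1/2}$, and these events are pairwise negatively correlated. By Chebyshev's inequality one of the balls is free with probability tending to one. By independence, the concentric ball of half its radius contains some $X_i$ with probability tending to one.
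\end{proof}

The rest of the paper proves Proposition \ref{peak}.

\subsubsection{The effective energy}

We fix a number $\delta$ with $\delta_*\leq\delta\leq L^{1.001}$, and we set
\begin{gather*}
\Lambda=\delta^\gamma,\qquad\ve=\delta^{-0.01},\qquad R=\delta^2,\\
h=\delta^{0.94},\qquad\ell=\delta^{0.95},\qquad s=\delta^{0.97},\qquad\theta=\delta^{0.996}.
\end{gather*}
Thus $h/\ell=\ve$, $\ell^2/s=\ve h$, both $\ell/s$ and $s/\theta$ are at most $\ve$, and $\theta\leq L$.

From now on $A\lesssim B$ means $A\leq\Lambda^CB$, and $A=O(B)$ means $|A|\lesssim B$, where the exponent $C$ depends only on $p$ and $d$. Only finitely many such exponents occur, and none of them depends on $\gamma$. We fix $\gamma\in(0,10^{-3})$ so that $\Lambda^C\leq\delta^{0.0001}$ for all of them, and we set $\kappa=\gamma/(4p)$. Finally $\delta_*$ is a large constant depending on $p$ and $\Omega_0$, so that $\Lambda$ absorbs multiplicative constants.

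We will use two consequences of convexity. For $x\in\Omega$ and $r\leq L$, the set $\Omega\cap B_r(x)$ contains a ball of radius $r/C$. For $r'\leq r$, the points of a ball of radius $r$ which are within distance $r'$ of $\partial\Omega$ have measure at most $Cr'r^{d-1}$.

Let $\cL$ be the set of $\Lambda$-Lipschitz functions on $\R^d$, and $\cL_0$ the subset of those which vanish at $0$. For $f\in\cL$ we write $f_z=f(z+\cdot)-f(z)$ and
$$Qf(y)=\min_{x\in\R^d}\,f(x)+c(y-x).$$
The minimum is attained at distance $O(1)$ from $y$, so $0\leq f-Qf\lesssim1$. Let $\chi$ be a smooth radial probability density supported in $B_1$, and set $\chi_r=r^{-d}\chi(\cdot/r)$ and $\chi^z=\chi_\ell(\cdot-z)$. For a weight $\zeta$ we define the localized dual energies
$$E(\zeta,f)=\int\zeta f\,d\mu-\int\zeta\,Qf\,d\nu,\qquad e_z(f)=E\big(\chi^z,f-f(z)\big).$$
The functional $e_z$ is convex, and it depends only on the restriction of $f_z$ to $B_{2\ell}$ and on the points lying in $B_\ell(z)$. If $B_{3\ell}(z)\subset\Omega$, $\varphi\in\cL_0$ and $i\in\{1,2,3,4\}$, we set
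$$m_i^z(\varphi)=\min\big\{e_z(f)\,:\,f\in\cL,\ |f_z-\varphi|\leq ih\mbox{ on }B_{2\ell}\big\},\qquad \bar m_i(\varphi)=\EE\,m_i^z(\varphi).$$
The points in $B_\ell(z)$ form two independent uniform samples of binomial sizes. So $\bar m_i$ does not depend on $z$ and is invariant under rotations. It is convex. By compactness and Fatou's lemma it is lower semicontinuous for the uniform convergence on $B_{2\ell}$. Comparing the constraints gives
\begin{equation}\label{mono}
\bar m_i(\varphi)\geq\bar m_{i+j}(\varphi')\quad\mbox{if }|\varphi-\varphi'|\leq jh\mbox{ on }B_{2\ell}.
\end{equation}
The effective energy is
$$H(\xi)=\bar m_4(x\mapsto\xi\cdot x),\qquad\xi\in B_\Lambda.$$
It is finite, convex, radial and lower semicontinuous, hence continuous. Testing with the linear function gives $H\leq c^*$.

\begin{lemma}\label{convex}
There is $C_1=C_1(p,d)$ such that, for $|\xi|\leq4$ and $|\xi'|=1/\Lambda$,
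$$H(\xi+\xi')+H(\xi-\xi')-2H(\xi)\geq\Lambda^{-C_1}.$$
\end{lemma}

\begin{proof}
For this proof we move the origin so that $z=0$. Let $a\in B_1$. Since the two samples are independent, translating $\nu$ by $\pm a$ and keeping $\mu$ fixed does not change the law of the points in $B_\ell$. Let $f_\pm\in\cL_0$ be minimizers in the definition of $m_4^0$ for these translated configurations, with slopes $\xi\pm\xi'$. Call $M_\pm$ the minimal values, so that $\EE M_\pm=H(\xi\pm\xi')$.

The function $f=(f_++f_-)/2$ is admissible for the slope $\xi$. With $q=\min\{p,2\}$ we have $c(x+a)+c(x-a)-2c(x)\lesssim|a|^q$ for $|x|\lesssim1$. Using the minimum point of $Qf(y)$ as a competitor in $Qf_\pm(y\pm a)$, we get
$$Qf(y)\geq\tfrac12Qf_+(y+a)+\tfrac12Qf_-(y-a)-O(|a|^q).$$
It follows that
$$2e_0(f)\leq\sum_\pm\left(M_\pm+\int\big(\chi_\ell(y\pm a)-\chi_\ell(y)\big)Qf_\pm(y\pm a)\,d\nu(y)\right)+O(|a|^q)\int\chi_\ell\,d\nu.$$
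In these integrals $Qf_\pm(y\pm a)=(\xi\pm\xi')\cdot(y\pm a)+O(h)$. The linear part contributes $\mp(\xi\pm\xi')\cdot a$ in expectation, and the remainder contributes $O(h/\ell)$. Hence
$$2H(\xi)\leq H(\xi+\xi')+H(\xi-\xi')-2\,\xi'\cdot a+O(|a|^q+\ve).$$
Since $q>1$, it is enough to take $a$ in the direction of $\xi'$, with $|a|$ a sufficiently large negative power of $\Lambda$.
\end{proof}

We say that $z$ is an \emph{inner point} if $z\in B_R$ and $B_{4\ell}(z)\subset\Omega$. Such points exist, because $\Omega\cap B_\theta$ contains a ball of radius $\theta/C$. The next lemma is where $d\geq3$ is needed.

\begin{lemma}\label{good}
There is an event $\cG_\delta$, of probability at least $1-e^{-N\sqrt\delta}$, on which the following holds.
\begin{itemize}
\item[(a)] For $z\in B_{2R}$ we have $(\mu+\nu)(B_\ell(z))\leq C\ell^d$ and $|\int\chi^z\,d(\mu-\nu)|\leq\ve/\delta$.
\item[(b)] For $z$ inner and $f\in\cL$ we have $e_z(f)\geq\bar m_3(f_z)-\ve$.
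\item[(c)] For $z$ inner and $\xi\in B_\Lambda$ there is $f\in\cL$, depending measurably on $(z,\xi)$, such that $|f_z(x)-\xi\cdot x|\leq5h$ on $B_{2\ell}$ and $e_z(f)\leq H(\xi)+\ve$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $2\ell$. Let $F$ be a function of the $2n$ points which changes by at most $\frac{M}{N\ell^d}(\mathbf 1_B(x)+\mathbf 1_B(x'))$ when one point moves from $x$ to $x'$. Reveal the points one at a time. The resulting martingale has increments bounded by $b=2M/(N\ell^d)$ and total conditional variance at most $V=CM^2/(N\ell^d)$. Freedman's inequality \cite{Freedman} bounds the probability of a deviation $x$ by $2\exp(-x^2/(2V+2bx))$, so
\begin{equation}\label{conc}
\PP\big(|F-\EE F|\geq aM\big)\leq2\exp(-N\ell^da^2/C)\quad\mbox{for }0<a\leq1.
\end{equation}

Let $Z=\delta^{-2}\mathbb Z^d$. Let $\mathcal N\subset\cL_0$ be an $h$-net of $\cL_0$ for the uniform norm on $B_{2\ell}$. By \cite{KT} we can take $\log\#\mathcal N\leq C(\Lambda\ell/h)^d\lesssim\delta^{0.01d}$. For each $z_0\in Z\cap B_{3R}$ we require the following quantities to be close to their means:
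\begin{itemize}
\item $\ell^{-d}(\mu+\nu)(B_{2\ell}(z_0))$, within $1$;
\item $\int\chi^{z_0}d(\mu-\nu)$, within $\ve/(2\delta)$;
\item if $B_{3\ell}(z_0)\subset\Omega$, all the $m_1^{z_0}(\varphi)$ with $\varphi\in\mathcal N$ and all the $m_4^{z_0}(x\mapsto\xi_0\cdot x)$ with $\xi_0\in Z\cap B_\Lambda$, within $\ve/2$.
\end{itemize}
This defines $\cG_\delta$. In the first two cases \eqref{conc} applies with $M=C$, and $\ell^da^2\geq\delta^{0.8}$. In the third it applies with $\ell\leq M\lesssim\ell$, and $\ell^da^2\geq\delta^{0.95d-1.93}\geq\delta^{0.01d+0.8}$. Both grids have at most $C\delta^{4d}$ points, so a union bound gives the required probability.

Property (a) follows by moving $z$ to a nearest point $z_0\in Z$. For $f\in\cL$, the bound on the masses gives $|e_z(f)-e_{z_0}(f)|\lesssim\delta^{-2}$, and we also have $|f_z-f_{z_0}|\lesssim\delta^{-2}$. If $\varphi\in\mathcal N$ is within $h$ of $f_{z_0}$, then by \eqref{mono}
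$$e_{z_0}(f)\geq m_1^{z_0}(\varphi)\geq\bar m_1(\varphi)-\ve/2\geq\bar m_3(f_z)-\ve/2,$$
which gives (b). For (c), round the coordinates of $\xi$ towards zero to get $\xi_0\in Z$, so that $H(\xi_0)\leq H(\xi)$. Then take a minimizer for $m_4^{z_0}(x\mapsto\xi_0\cdot x)$. Only finitely many functions are used, so the choice is measurable.
\end{proof}

\subsubsection{Approximation}

In this part we assume \eqref{growth} and we work on $\cG_\delta$. By the choice of $\kappa$, the function $u$ is $\Lambda$-Lipschitz on $\Omega\cap B_R$, and every edge with an endpoint in $B_{2R}$ has length at most $\Lambda$.

We record two elementary estimates, for $z\in B_R$ and $f,f'\in\cL$. First, (a) gives
\begin{equation}\label{constants}
e_z(f)-e_z(f')=E(\chi^z,f)-E(\chi^z,f')+O(\ve)\quad\mbox{if }|f(z)-f'(z)|\lesssim\delta.
\end{equation}
Second,
\begin{equation}\label{crude}
|E(\zeta,f)|\lesssim M\quad\mbox{if }\ \spt\,\zeta\subset B_\ell(z),\quad|\nabla\zeta|\leq M\ell^{-d-1},\quad|f(z)|\leq\ell.
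\end{equation}
Indeed, $E(\zeta,f)=\int\zeta(f-Qf)\,d\nu+\int\big((\zeta f)(x)-(\zeta f)(y)\big)d\pi$. Here $|\zeta|$ and $\Lip(\zeta f)$ are $O(M\ell^{-d})$, the edges have length at most $\Lambda$, and the mass involved is at most $C\ell^d$. In particular $e_z(f)=O(1)$. Together with (c) and $H\leq c^*$, this gives $H=O(1)$ on $B_\Lambda$.

We now compare $H$ with the averaged energy $\bar e_z(f)=\int\chi_s(z-z')\,e_{z'}(f)\,dz'$. The second part of the next lemma is a quantitative form of the usual gluing of local minimizers in homogenization (see \cite{DM}).

\begin{lemma}\label{homog}
Let $\Omega'=\{z\in B_{R/2}:B_{4s}(z)\subset\Omega\}$. For $f\in\cL$ and $z\in\Omega'$ we have
\begin{equation}\label{lower}
\bar e_z(f)\geq H\big(\nabla(\chi_s*f)(z)\big)-\ve.
\end{equation}
For every $4$-Lipschitz function $w$ on $\R^d$ there is $\tilde w\in\cL$ with $|\tilde w-w|\leq5s$ and, for $z\in\Omega'$,
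\begin{equation}\label{upper}
\bar e_z(\tilde w)\leq\big(\chi_s*\chi_s*H(\nabla w)\big)(z)+O(\ve).
\end{equation}
\end{lemma}

\begin{proof}
Set $\bar f=\chi_s*f$. The average of $f_{z'}$ against $\chi_s(z-z')$ is $\bar f_z$. So (b) and Jensen's inequality for $\bar m_3$ give $\bar e_z(f)\geq\bar m_3(\bar f_z)-\ve$. On $B_{2\ell}$ we have $|\bar f_z(x)-\nabla\bar f(z)\cdot x|\leq C\Lambda\ell^2/s\leq h$, and \eqref{lower} follows from \eqref{mono}.

Set $\bar w=\chi_s*w$. For $z$ inner, let $f$ be given by (c) with $\xi=\nabla\bar w(z)$, and define
$$F^z=\ve\bar w+(1-\ve)\big(f-f(z)+\bar w(z)\big).$$
By convexity $e_z(F^z)\leq H(\nabla\bar w(z))+O(\ve)$. For the other $z$ put $F^z=\bar w$. In all cases $|F^z-\bar w|\leq6h$ on $B_{2\ell}(z)$ and $\Lip(F^z)\leq4\ve+(1-\ve)\Lambda$. We define
$$\tilde w(x)=\int\chi^z(x)F^z(x)\,dz,$$
so that $|\tilde w-\bar w|\leq6h$ and $|\tilde w-w|\leq5s$. Since $\int(\chi^z(x)-\chi^z(y))\,dz=0$ and $h/\ell=\ve$, we have for $|x-y|\leq\ell$
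$$\left|\tilde w(x)-\int\chi^z(y)F^z(x)\,dz\right|\leq C\ve|x-y|.$$
This has two consequences. First, $\Lip(\tilde w)\leq(1-\ve)\Lambda+C\ve\leq\Lambda$. Second, choosing for $x$ the minimum point of $Q\tilde w(y)$,
$$Q\tilde w(y)\geq\int\chi^z(y)\,QF^z(y)\,dz-O(\ve).$$
Fix $z_0\in\Omega'$ and let $\Theta=(\chi_s*\chi_\ell)(\cdot-z_0)$. The last inequality, (a) and \eqref{constants} give
\begin{align*}
\bar e_{z_0}(\tilde w)-\bar e_{z_0}(\bar w)&=E(\Theta,\tilde w)-E(\Theta,\bar w)+O(\ve)\\
&\leq\int\big(E(\Theta\chi^z,F^z)-E(\Theta\chi^z,\bar w)\big)\,dz+O(\ve).
\end{align*}
In the integrand we replace $\Theta$ with the constant $\chi_s(z_0-z)$. The weight $\zeta=(\Theta-\chi_s(z_0-z))\chi^z$ vanishes unless $|z-z_0|\leq2s$, and it satisfies the condition in \eqref{crude} with $M=C\ell s^{-d-1}$. Applying \eqref{crude} to $F^z-\bar w(z)$ and to $\bar w-\bar w(z)$, the total error is $O(\ell/s)$. Using \eqref{constants} again,
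$$\bar e_{z_0}(\tilde w)-\bar e_{z_0}(\bar w)\leq\int\chi_s(z_0-z)\big(e_z(F^z)-e_z(\bar w)\big)\,dz+O(\ve).$$
The terms with $\bar w$ cancel, and all the points $z$ involved are inner. We get \eqref{upper} from $H(\nabla\bar w)\leq\chi_s*H(\nabla w)$.
\end{proof}

We can now prove the estimate that will be iterated. Its main feature is that no constant multiplies $K$.

\begin{lemma}\label{improve}
Let $K\in[0,1]$ and suppose that $|u(x)-u(y)|\leq K|x-y|+\delta$ on $\Omega\cap B_R$. Then
$$|u(x)-u(y)|\leq(K+3\delta^{-\gamma})|x-y|+\delta^{0.997}\quad\mbox{on }\Omega\cap B_{R/5}.$$
\end{lemma}

\begin{proof}
\emph{Extension and implicit step.} Let $f$ be the composition of $u$ with the nearest point projection onto $\Omega\cap B_R$. The projection is $1$-Lipschitz, so $f\in\cL$ and $|f(x)-f(y)|\leq K|x-y|+\delta$ on $\R^d$. For the same reason, and by \eqref{dual},
\begin{equation}\label{equal}
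Qf(y)=f(x)+c(y-x)\quad\mbox{for }(x,y)\in\Gamma\mbox{ with }x,y\in B_R.
\end{equation}
Choose a smooth strictly convex $W$ with $\Omega\subset W\subset\Omega+B_1$. Choose $\tilde H=G(|\cdot|)$ as in Lemma \ref{implicit}, with $|\tilde H-H|\leq\ve$ on $B_\Lambda$. For this it is enough to approximate the profile of $H$ by an even, convex, piecewise affine function, to convolve in $\R^d$ with a radial kernel, and to add a small multiple of $|\xi|^2$.

With $\lambda=1/\Lambda$, Lemma \ref{convex} gives
$$\lambda\big(G'(K+3\lambda)-G'(K+\lambda)\big)\geq G(K+3\lambda)+G(K+\lambda)-2G(K+2\lambda)\geq\tfrac12\Lambda^{-C_1}.$$
We take $\tau=\Lambda^{C_1}\delta^2$. By Lemma \ref{implicit}, the minimizer $w$ of \eqref{step} satisfies $\Lip(w)\leq K+3\delta^{-\gamma}\leq4$. We extend $w$ to $\R^d$ by projection onto $\overline W$ and set $g=f-w$, which is $2\Lambda$-Lipschitz. It remains to prove $|g|\leq\frac12\delta^{0.997}$ on $\Omega\cap B_{R/5}$.

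The field $J=\nabla\tilde H(\nabla w)$ satisfies $|J|\leq G(5)-G(4)\lesssim1$ and
\begin{equation}\label{EL}
\int_WJ\cdot\nabla\varphi=\frac1\tau\int_Wg\,\varphi\quad\mbox{for all Lipschitz }\varphi.
\end{equation}
Take $\varphi=(\delta-|\cdot-x|)_+$ with $x\in W$, and use $|W\cap B_\delta(x)|\leq2^d|W\cap B_{\delta/2}(x)|$. We see that a weighted mean of $g$ on $B_\delta(x)$ is $O(\tau/\delta)$. Hence $|g|\lesssim\delta$ on $\Omega+B_\delta$.

\emph{Level sets.} Put $A(k,r)=\{x\in\Omega\cap B_r:g(x)>k\}$ and $I=2001d$. Let $k\geq\theta$, and let $r$ and $r'=r+R/(4I)$ belong to $[R/4,R/2]$. Writing $A'=A(k-\theta,r')$, we will prove
\begin{equation}\label{decay}
|A(k+\theta,r)|\leq\delta^{-0.001}|A'|.
\end{equation}

Let $\eta_0$ be a cut-off function equal to $1$ on $B_r$, supported in $B_{(r+r')/2}$, with $|\nabla\eta_0|\leq C/R$. Let $\beta:\R\to[0,1]$ be equal to $0$ up to $k-\theta/2$, equal to $1$ after $k-\theta/4$, and affine in between. We use the weight $\eta=\eta_0\,\beta(g)$, for which $|\nabla\eta|\lesssim1/\theta$.

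Let $S$ be the set of points within distance $5s$ of both $\Omega$ and $\spt\,\eta$. Let $S_\partial$ be the part of $S$ within distance $5s$ of $\partial\Omega$. We claim that
\begin{equation}\label{sizes}
|S|+\mu(S)\lesssim|A'|,\qquad|S_\partial|\lesssim\ve|A'|.
\end{equation}
Indeed, set $\theta'=\theta/\Lambda^2$ and take a maximal $2\theta'$-separated family $(z_i)$ in the projection of $S$ onto $\Omega$. The sets $\Omega\cap B_{\theta'}(z_i)$ are essentially disjoint and have measure at least $(\theta')^d/C$. They lie in $A'$, because $g$ is $2\Lambda$-Lipschitz. The balls $B_{3\theta'}(z_i)$ cover $S$. Each of them has $\mu$-measure at most $C(\theta')^d$ by (a), and meets $S_\partial$ in a set of measure at most $Cs(\theta')^{d-1}$. This gives \eqref{sizes}.

\emph{Using the optimality of the matching.} Let $\tilde w$ be given by Lemma \ref{homog}, and set
$$U=\max\{f-k,\tilde w\}\in\cL,\qquad\psi=U-\tilde w,\qquad\bar\eta=\chi_\ell*\chi_s*\eta.$$
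We have $\psi=(g-k)_++O(s)$, and so $\psi=O(\delta)$ on $S$. If $(x,y)\in\Gamma$ and $\bar\eta(y)>0$, then $x,y\in B_R$. From \eqref{equal} and $Q\tilde w(y)\leq\tilde w(x)+c(y-x)$ we get $(Qf-Q\tilde w)(y)\geq(f-\tilde w)(x)$. Since $QU\geq\max\{Qf-k,Q\tilde w\}$, it follows that
\begin{equation}\label{along}
QU(y)-Q\tilde w(y)\geq\psi(x).
\end{equation}
By \eqref{constants}, \eqref{sizes} and \eqref{along},
\begin{align*}
\int\eta(z)\big(\bar e_z(U)-\bar e_z(\tilde w)\big)dz&=E(\bar\eta,U)-E(\bar\eta,\tilde w)+O(\ve|A'|)\\
&\leq\int\big(\bar\eta(x)-\bar\eta(y)\big)\psi(x)\,d\pi+O(\ve|A'|).
\end{align*}
Where the last integrand is not zero we have $|x-y|\leq\Lambda$, $x\in S$ and $g(x)\geq k-O(s)$. Then $\eta=\eta_0$ on $B_{3s}(x)$, and $|\bar\eta(x)-\bar\eta(y)|\lesssim1/R$. The integral is therefore $O(\mu(S)\,\delta/R)$, and
\begin{equation}\label{optimal}
\int\eta(z)\big(\bar e_z(U)-\bar e_z(\tilde w)\big)dz\lesssim\ve|A'|.
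\end{equation}

\emph{Using the equation for $w$.} For $z\in\Omega'$ we insert \eqref{lower} and \eqref{upper} in \eqref{optimal}. The other points which contribute lie in $S_\partial$, where all the terms are $O(1)$. Next we move the kernel $\chi_s*\chi_s$ from $H(\nabla w)$ to $\eta\mathbf 1_W$. The function $\chi_s*\chi_s*(\eta\mathbf 1_W)-\eta\mathbf 1_W$ is supported in $S$, is bounded by $1$, and is $O(s/\theta)$ outside $S_\partial$. Finally we replace $H$ with $\tilde H$. By \eqref{sizes} each of these operations costs $O(\ve|A'|)$. With $\bar U=\chi_s*U$, convexity then gives
$$\int_W\eta\,J\cdot\nabla(\bar U-w)\leq\int_W\eta\big(\tilde H(\nabla\bar U)-\tilde H(\nabla w)\big)\lesssim\ve|A'|.$$
Note that $\bar U-w=(g-k)_++O(s)$, and that $\beta'(g)=0$ where $g\geq k$. Hence
$$\int_W|\bar U-w|\,|J|\,|\nabla\eta|\lesssim\left(\frac\delta R+\frac s\theta\right)|S|\lesssim\ve|A'|.$$
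We take $\varphi=\eta(\bar U-w)$ in \eqref{EL}. Since $|g|\,s/\tau\lesssim\ve$ on $S$, we find
$$\frac{\theta^2}{\tau}|A(k+\theta,r)|\leq\frac1\tau\int_W\eta\,g\,(g-k)_+\lesssim\ve|A'|.$$
As $\ve\tau/\theta^2\lesssim\delta^{-0.002}$, this proves \eqref{decay}.

\emph{The uniform bound.} Applying \eqref{decay} $I$ times, with $k=\theta,3\theta,\dots$ and decreasing radii, we obtain
$$|A(2I\theta,R/4)|\leq\delta^{-0.001I}|B_{R/2}|\leq1.$$
If $g(x)>(2I+1)\theta$ at some $x\in\Omega\cap B_{R/5}$, this set would contain $\Omega\cap B_{\theta'}(x)$, whose measure is larger than $1$. Hence $g\leq(2I+1)\theta\leq\frac12\delta^{0.997}$ on $\Omega\cap B_{R/5}$.

The bound on $-g$ is obtained in the same way. We define the level sets and $\eta$ with $-g$, and we take $U=\min\{f+k,\tilde w\}$. Then $QU=\min\{Qf+k,Q\tilde w\}$, so \eqref{along} still holds. Both $\psi$ and $\bar U-w$ now equal $-(-g-k)_++O(s)$, and the other steps are unchanged.
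\end{proof}

\subsubsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{peak}]
We normalize $u(0)=0$. Set $\delta_0=L^{1.001}$ and $\delta_{j+1}=\delta_j^{0.997}$. Let $\cG$ be the intersection of the events $\cG_{\delta_j}$ over the indices with $\delta_j\geq\delta_*$. By Lemma \ref{good} its complement has probability at most $Ce^{-N}$. We claim that, on $\cG$, the bound \eqref{growth} implies
\begin{equation}\label{sublinear}
|u(x)|+|v(x)|\leq C(1+|x|)^{1-\gamma/2}\quad\mbox{on }\Omega.
\end{equation}

If $|x|^{0.999}<\delta_*$, the estimate on $u$ follows from $|\nabla u|\leq D^{p-1}$. Otherwise $\delta_0\geq\delta_*$, and \eqref{growth} bounds the oscillation of $u$ on $\Omega$ by $CL^{1+\kappa(p-1)}\leq\delta_0$. We can then iterate Lemma \ref{improve} starting from $K_0=0$, since $\delta_{j+1}^2\leq\delta_j^2/5$. As long as $\delta_{j-1}\geq\delta_*$ we get
$$|u(y)-u(y')|\leq K_j|y-y'|+\delta_j\ \mbox{ on }\Omega\cap B_{\delta_j^2},\qquad K_j=\sum_{i<j}3\delta_i^{-\gamma}\leq6\delta_{j-1}^{-\gamma}\leq1.$$
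Choose $j$ with $\delta_j\leq|x|^{0.999}<\delta_{j-1}$. Then $|x|\leq\delta_j^2$, and $|u(x)|\leq6|x|^{1-0.999\gamma}+|x|^{0.999}$. The estimate on $v$ follows, because $|v(y)-u(x)|\leq C(1+|x|)^{\kappa p}$ for partners. This proves \eqref{sublinear}.

For an integer $m$, let $\cG'_m$ be the event on which
$$\big|\mu(P)-|P\cap\Omega|\big|+\big|\nu(P)-|P\cap\Omega|\big|\leq m^{-d-1}$$
for all the cubes $P$ of the grid of mesh $1/m$ in $[-m,m]^d$. By Bernstein's inequality its complement has probability at most $C_me^{-N/C_m}$. It is enough to find $m$, depending only on $p$ and $\Omega_0$, such that on $\cG'_m$ the conditions \eqref{growth}, \eqref{sublinear} and $\sup_{\Omega\cap B_1}D\geq1$ cannot hold together.

Suppose that no such $m$ exists. For every $m$ we then have a counterexample $\Omega_m,\pi_m,u_m,v_m$. Each $\Omega_m\cap B_1$ contains a ball of radius $1/C$. Along a subsequence, $\Omega_m$ converges locally in the Hausdorff sense to a closed convex set $\Omega_\infty$ with non-empty interior.

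By \eqref{growth}, the partners of points of a bounded set stay in a bounded set, uniformly in $m$ and in both directions. The functions $u_m,v_m$, extended by projection, are thus locally equi-Lipschitz and bounded. Along a further subsequence they converge locally uniformly to functions $u,v$, and $\pi_m$ converges vaguely to a measure $\pi$. Both marginals of $\pi$ are the Lebesgue measure on $\Omega_\infty$. Properties \eqref{dual}, \eqref{contact} and \eqref{sublinear} pass to the limit, and the limit set $\Gamma$ contains a pair with $|x-y|\geq1$. This contradicts Lemma \ref{liouville}.
\end{proof}

\end{document}
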